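\documentclass{amsart}
\usepackage{amssymb, amsmath, amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\cd}{\operatorname{cd}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{String homology, Tate cohomology, and closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound from below the length of the loops that carry the rational Tate cohomology of a free loop space. Applying this bound to a closed Riemannian manifold $M$, we show that $M$ has infinitely many contractible closed geodesics unless $\pi_1 M$ is of type $FP$ over $\Q$, and infinitely many closed geodesics if $\pi_1 M$ has a distorted element. No assumption is made on the metric. We also prove Burghelea's conjecture for elements whose centralizer is of type $FP$ over $\Q$.
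\end{abstract}
\maketitle

\section{Introduction}

In \cite{cs}, Chas and Sullivan discovered a Lie bracket on the string homology $H_*^{S^1}(LM)$ of a closed oriented manifold. Westerland \cite{wes} placed this bracket in an action of the gravity operad, built a second gravity algebra from the homotopy fixed points of the circle action, and related the two by the norm map, whose cofiber is Tate cohomology. For the little disks the Tate term vanishes in arity above one. For $LM$ it does not, and Goodwillie \cite{goo} showed that rationally it depends only on $\pi = \pi_1 M$. This paper asks how long loops must be in order to carry it. The answer bears on the oldest question about $LM$: whether every closed Riemannian manifold of dimension at least two has infinitely many closed geodesics.

For finite $\pi$, the classical results on that question are \cite{gm,vs}, and a solution has been announced in \cite{oai,fin}. For infinite $\pi$, it has been answered for special classes of groups, such as abelian and virtually nilpotent groups \cite{bh,bal} and groups with a hard word problem \cite{gro,nab}. When two different powers of a nontrivial element are conjugate, it was answered for generic metrics in \cite{btz}. Infinite groups with finitely many conjugacy classes have been a standing obstacle; see the introduction of \cite{jm}.

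Recall that $\pi$ is \emph{of type $FP$ over $\Q$} if $\Q$ has a finite resolution by finitely generated projective $\Q\pi$-modules. An element $g$ is \emph{distorted} if it has infinite order and the word length of $g^j$ is $o(j)$.

\begin{theorem} \label{main}
Let $M$ be a closed connected Riemannian manifold with fundamental group $\pi$.
\begin{enumerate}
\item If $\pi$ is not of type $FP$ over $\Q$, then $M$ has infinitely many geometrically distinct contractible closed geodesics.
\item If $g \in \pi$ is distorted, then infinitely many geometrically distinct closed geodesics are freely homotopic to positive powers of $g$.
\end{enumerate}
\end{theorem}

An element of infinite order with two different positive powers conjugate is distorted. This gives:

\begin{corollary}
If $\pi$ has finitely many conjugacy classes and is not a torsion group, then every Riemannian metric on $M$ has infinitely many geometrically distinct closed geodesics.
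\end{corollary}

The theorem rests on an estimate in string homology. Write $L_g \subseteq LM$ for the component of $g \in \pi$. Put $\ell(\gamma) = (\int_0^1 |\dot\gamma|^2)^{1/2}$, which bounds the length of $\gamma$, and let $L_g^{\leq T}$ be its sublevel set. Let $Z_g$ be the centralizer of $g$, let $N_g = Z_g/\langle g \rangle$, and let $u \in H^2(BS^1;\Z)$ be a generator. There is a natural map $\theta: (L_g)_{hS^1} \to BN_g$, recalled in section \ref{string_section}.

\begin{theorem} \label{string}
There is a constant $C = C(M)$ such that for all $g \in \pi$, all $T \geq 2$ and all $\Q N_g$-modules $W$, the map
$$\theta_*: H_m^{S^1}(L_g^{\leq T}; W) \to H_m(N_g; W)$$
is zero for $m \geq CT/\log T$. If $g$ has infinite order, then $u^k = 0$ in $H^{2k}_{S^1}(L_g^{\leq T};\Q)$ for $2k \geq CT/\log T$.
\end{theorem}

What matters is that $T/\log T$ is sublinear. If there are only finitely many closed geodesics, Morse theory carries homology of degree $m$ on loops of length $O(m)$. Tate cohomology supplies classes that cannot be carried so cheaply.

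We do not settle the closed geodesic problem. Our method says nothing about groups of type $FP$ over $\Q$ that have no distorted element.

\section{Summary of the paper}

Coefficients are rational unless others are named. Free loop spaces of manifolds are taken in the Sobolev $H^1$ topology.

\subsection{Sparse cycles}

Theorem \ref{string} reduces to a statement about graphs. For a countable graph with vertex set $V$, let $K_n$ be the simplicial complex whose simplices are the nonempty subsets of $V$ lying in a connected subgraph with at most $n$ vertices.

\begin{theorem} \label{sparse}
There is an absolute constant $m_0$ with the following property. Let a group $N$ act on a countable graph of valence at most $D$, where $D \geq 2$, freely on its vertices. If
$$m \geq m_0 \quad \text{and} \quad 60\, n \log D \leq m \log m, \leqno{(*)}$$
then $H_m((K_n)_{hN}; W) \to H_m(N; W)$ is zero for every $\Q N$-module $W$.
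\end{theorem}

The order $m \log m$ is sharp (Example \ref{sharp}). We do not know whether $T/\log T$ is sharp for manifolds.

Several ideas here come from elsewhere. The principle that small local volume lowers dimension appears in the work of Papasoglu \cite{pap}, following Guth, and in an equivariant, measured form in that of Braun and Sauer \cite{bs}. We also recall a 2026 preprint of OpenAI that proves the Bass trace conjecture by showing, with separating filtrations, that high powers of an Euler class vanish on sparse cycles. We have not been able to consult it and describe it from memory. The idea that sparseness forces vanishing in high degrees should be credited to that work, and we claim no priority for Example \ref{bass}. Our proof combines random Voronoi partitions, in the manner of \cite{mpx}, with the Moser--Tardos algorithm \cite{mt}, whose measurable theory is developed in \cite{ber}.

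\subsection{Tate cohomology}

Write $\widehat H_*(Y) = \pi_*((H\Q \wedge Y_+)^{tS^1})$ for an $S^1$-space $Y$. It vanishes exactly when the norm map from $\Sigma H_*^{S^1}(Y)$ to the continuous homology of \cite{wes} is an isomorphism. Classically this holds when $Y$ is a finite $S^1$-complex without fixed points. We prove a version in which only the underlying homotopy type is finite.

Call a connected space $Y$ of CW type \emph{$\Q$-finite of dimension $\leq d$} if the chains of its universal cover are homotopy equivalent to a complex of finitely generated projective $\Q\pi_1 Y$-modules in degrees $0, \dots, d$. Every finitely dominated space is $\Q$-finite.

\begin{theorem} \label{tate}
Let $S^1$ act on a space $Y$ that is $\Q$-finite of dimension $\leq d$. If an orbit has infinite order in $\pi_1 Y$, then $H_j^{S^1}(Y) = 0$ for $j \geq d$, and $\widehat H_*(Y) = 0$.
\end{theorem}

Burghelea \cite{bur} conjectured that if $B\pi$ is a finite complex, then the component $L_g B\pi$ has no rational Tate cohomology when $g$ has infinite order. The conjecture is known for many classes of groups, and fails for some groups of type $F_\infty$; see \cite{em}.

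\begin{corollary} \label{burghelea}
Let $g$ be an element of infinite order in a group $\pi$, with $Z_g$ of type $FP$ over $\Q$. Then $\cd_\Q N_g < \cd_\Q Z_g$ and $\widehat H_*(L_g B\pi) = 0$.
\end{corollary}

For a closed oriented aspherical manifold, the two gravity algebras of \cite{wes} therefore agree rationally on every such component. The conjecture remains open for other centralizers.

\subsection{Structure of the paper}

Section \ref{chain_section} proves Theorem \ref{sparse}, and section \ref{string_section} deduces Theorem \ref{string}. In section \ref{tate_section} we extract a splitting from Goodwillie's theorem and prove Theorem \ref{tate}. Section \ref{geodesic_section} proves Theorem \ref{main}, and section \ref{example_section} gives examples. The proofs of three lemmas are postponed to section \ref{tech_section}.

\section{Constructing a degenerate chain map} \label{chain_section}

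Fix the data of Theorem \ref{sparse}. Let $E_i = \Lambda^{i+1}\R[V]$ be the oriented chains of the full simplex on $V$. Finite subsets of $V$ have finite stabilizers. So $E_*$ is a projective resolution of $\R$ over $\R N$, and its subcomplex $C_*(K_n;\R)$ also consists of projectives. We will construct an equivariant, augmentation-preserving chain map from the $m$-skeleton of $K_n$ to $E_*$ that is zero in degree $m$.

\subsection{Scores and ties}

A point $\mu$ of $K_n$ is a probability measure on $V$. Given labels $r = (r_x) \in \R^V$, define the \emph{score} of $x \in V$ at $\mu$ to be $r_x - f_x(\mu)$, where
$$f_x(\mu) = \sum_v \mu(v) \dist(x,v).$$
For a simplex $\sigma$, let $B_\sigma$ be the set of vertices within distance $3n$ of $\sigma$. Suppose that $|r_x| \leq n$ for all $x$, and let $\mu \in \sigma$. Vertices of $\sigma$ then score more than $-2n$, and vertices outside $B_\sigma$ score less than $-2n$. So the greatest score is attained, and only in $B_\sigma$. We call the vertices attaining it the \emph{winners} at $\mu$.

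Put $\lambda = 16 \log D$. Let the $r_x$ be independent, with distribution function $G(t) = \exp(-e^{-\lambda t})$. For an $m$-simplex $\sigma$ and $\delta \geq 0$, let $A_\sigma^\delta$ be the following event: at some $\mu \in \sigma$, at least $m+1$ vertices of $B_\sigma$ score within $\delta$ of the maximum over $B_\sigma$.

\begin{lemma} \label{tie}
$\Pr(A^0_\sigma) \leq e\,(2e\lambda n/m^{3/2})^m$.
\end{lemma}

By $(*)$, this bound is at most $e(2\log m/\sqrt m)^m$. We choose $m_0$ so that the latter is less than $m^{-m/4}$. Using $(*)$ again, $\Pr(A_\sigma^0) < D^{-15n}$.

As $\delta \to 0$, the closed sets $A_\sigma^\delta$ decrease to $A_\sigma^0$, because $\sigma$ is compact. Their probabilities depend only on the matrix of distances between $B_\sigma$ and $\sigma$, for which there are finitely many possibilities. So we may fix $\delta > 0$ such that the events $A_\sigma := A_\sigma^\delta$ all have probability at most $D^{-15n}$. For a vertex $x$, let $A_x$ be the event $|r_x| > n$. Its probability is at most $2e^{-\lambda n} \leq D^{-15n}$.

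\subsection{Avoiding ties invariantly}

\begin{lemma} \label{lll}
Let $N$ act on countable sets $V$ and $\mathcal A$, and let $(r_v)_{v \in V}$ be independent and identically distributed. To each $A \in \mathcal A$ assign, equivariantly, a nonempty finite set $V_A \subseteq V$ and a Borel event of probability at most $p$ that depends only on the $r_v$ with $v \in V_A$. Suppose that each $V_A$ meets at most $R$ of the sets $V_{A'}$, itself included, and that $4pR < 1$. Then there is an $N$-invariant probability measure on $\R^V$ for which, almost surely, none of the events occurs.
\end{lemma}

We apply this to the events $A_x$ and $A_\sigma$, with variable sets $\{x\}$ and $B_\sigma$. A connected set of at most $n$ vertices is traced out, from any of its points, by a walk of length at most $2n-2$. Hence each vertex lies in at most $2^n D^{2n} \leq D^{3n}$ simplices of $K_n$. If two variable sets meet, the simplices indexing them lie within $8n$ of one another, and a ball of radius $8n$ has at most $D^{8n+1}$ vertices. So we may take $R = D^{12n}$ and $p = D^{-15n}$. Then $4pR \leq 1/2$. Let $\nu$ be the invariant measure that results.

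\begin{proof}[Proof of Theorem \ref{sparse}]
The finite values of $f_x$ vary by at most $n$ on a simplex. Take an iterated barycentric subdivision of the $m$-skeleton $K$ of $K_n$, so fine that they vary by at most $\delta/2$ on each small simplex.

Let $r$ avoid all the events, and let $w_r(\mu) \in \R[V]$ be the average of the winners at $\mu$. Define $\Phi_r: C_*(K;\R) \to E_*$ to be subdivision followed by
$$[\mu_0, \dots, \mu_i] \mapsto w_r(\mu_0) \wedge \dots \wedge w_r(\mu_i).$$
Each $w_r(\mu)$ has augmentation $1$, so $\Phi_r$ is an augmentation-preserving chain map.

Let $[\mu_0, \dots, \mu_m]$ be a small simplex inside an $m$-simplex $\sigma$. A winner at any $\mu_i$ lies in $B_\sigma$ and scores within $\delta$ of the maximum at $\mu_0$. Since $A_\sigma$ does not occur, there are at most $m$ such vertices. The $m+1$ vectors $w_r(\mu_i)$ are therefore linearly dependent, and $\Phi_r = 0$ in degree $m$.

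For each simplex $\tau$, the chain $\Phi_r(\tau)$ is a measurable function of $r$ with finitely many values. Put $\Phi = \int \Phi_r \, d\nu$. We have $\Phi_{\gamma r}(\gamma\tau) = \gamma\Phi_r(\tau)$ for $\gamma \in N$, and $\nu$ is invariant, so $\Phi$ is equivariant. By projectivity it is equivariantly homotopic to the inclusion $C_*(K;\R) \subseteq E_*$.

After tensoring with $W$ over $\Q N$, every $m$-cycle of $K_n$ thus bounds in $E_*$. This proves the theorem for $W \otimes \R$. It follows for $W$, since $H_m(N;W)$ injects into $H_m(N; W \otimes \R)$.
\end{proof}

\section{String homology} \label{string_section}

Let $P_g$ be the space of paths $\gamma: \R \to \Mt$ with $\gamma(t+1) = g\gamma(t)$. The group $Z_g$ acts freely on $P_g$, with quotient $L_g$. So $\hat L_g = P_g/\langle g \rangle$ is a regular cover of $L_g$ with group $N_g$. Its points are loops in $M_g = \Mt/\langle g \rangle$, and the circle acts on it, commuting with $N_g$. We define
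$$\theta: (L_g)_{hS^1} \simeq (\hat L_g)_{h(N_g \times S^1)} \to BN_g$$
to be the projection. On fundamental groups it is induced by the map $\pi_1 L_g \to Z_g$, which sends the class of an orbit to $g$.

\begin{lemma} \label{euler}
Let $Y$ be a connected $S^1$-space. Let $\pi_1 Y \to Z$ be a homomorphism sending the class of an orbit to a central element $g$ of infinite order. Then $u \in H^2_{S^1}(Y;\Z)$ is pulled back along the induced map $Y_{hS^1} \to B(Z/\langle g \rangle)$.
\end{lemma}

\begin{proof}
Maps to aspherical spaces are determined by fundamental groups. So the circle fibration $Y \to Y_{hS^1}$ maps to the circle fibration $BZ \to B(Z/\langle g \rangle)$, by an equivalence on fibers. Up to sign, $u$ is the Euler class of the first.
\end{proof}

\begin{proof}[Proof of Theorem \ref{string}]
Cover $M$ by finitely many embedded open balls of radius less than $1$, and choose a subordinate partition of unity. Lift both to $M_g$, obtaining sets $U_v$ and functions $\rho_v$ for $v \in V$. Join $v$ to $v'$ when $U_v$ meets $U_{v'}$. The group $N_g$ acts on this graph, freely on $V$.

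There is a $D \geq 2$ such that every ball of radius $2$ in $\Mt$ meets at most $D$ lifted sets. The same then holds in $M_g$, for every $g$. So the graph has valence at most $D$. A loop of length at most $T$ meets at most $n = \lfloor 2DT \rfloor$ of the $U_v$, and those it meets span a connected subgraph. The formula
$$\gamma \mapsto \Big( \int_0^1 \rho_v(\gamma(t))\, dt \Big)_{v \in V}$$
therefore defines a map $\hat L_g^{\leq T} \to K_n$. This map is $N_g$-equivariant and $S^1$-invariant. Hence the restriction of $\theta$ to $(L_g^{\leq T})_{hS^1}$ factors through $(K_n)_{hN_g}$.

Take $C = \max(m_0, 240 D \log D)$. If $m \geq CT/\log T$, then $m \geq C\sqrt T$, so $m \log m \geq CT/2$. Thus $(*)$ holds, and Theorem \ref{sparse} gives the first claim. If $g$ has infinite order, then $u^k$ is in the image of $\theta^*$ by Lemma \ref{euler}. It therefore evaluates to zero on $H_{2k}^{S^1}(L_g^{\leq T})$ when $2k \geq CT/\log T$.
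\end{proof}

\section{Tate cohomology} \label{tate_section}

We use the usual chain models. For an $S^1$-space $Y$, the action of the fundamental cycle of $S^1$ gives an operator $\Delta$ of degree $1$ on the normalized singular chains $C_*(Y)$. Give $u$ degree $-2$, and equip
$$CP(Y) = C_*(Y)((u)), \qquad CC(Y) = C_*(Y)((u))/uC_*(Y)[[u]]$$
with the differential $\partial + u\Delta$. These complexes are functorial in $Y$. They compute $\widehat H_*(Y)$ and $H_*^{S^1}(Y)$, and $CP(Y)$ is the inverse limit of shifts of $CC(Y)$ along $u$.

\subsection{Contractible loops}

Goodwillie's theorem \cite[IV.2, V.3]{goo} says, in particular, that $CP(LX) \to CP(pt)$ is a quasi-isomorphism for every simply connected $X$. No finiteness is required of $X$. Here $L_1$ is the space of contractible loops, so that $N_1 = \pi$ and $\hat L_1 = L\Mt$.

\begin{proposition} \label{split}
The map $\theta_*: H_*^{S^1}(L_1; W) \to H_*(\pi; W)$ has a section, natural in the $\Q\pi$-module $W$.
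\end{proposition}

\begin{proof}
The map $\theta_*$ is obtained by applying $- \otimes^{\mathbf L}_{\Q\pi} W$ to the augmentation $CC(L\Mt) \to \Q$. Consider the $\pi$-equivariant chain maps
$$\Q \longrightarrow \Q((u)) = CP(pt) \xleftarrow{\ \simeq\ } CP(L\Mt) \longrightarrow CC(L\Mt).$$
By Goodwillie's theorem they define a morphism in the derived category of $\Q\pi$-modules. It is a section of the augmentation, since $CP \to CC \to \Q$ is natural for the map $L\Mt \to pt$.
\end{proof}

\subsection{Circle actions on finite homotopy types}

\begin{lemma} \label{bounded}
Let $N$ be a countable group, and $F$ a nonnegatively graded complex of based free $\Q N$-modules with an augmentation $\varepsilon: F \to \Q$. Suppose that one finite set $S \subseteq N$ supports all matrix entries of all the differentials. Then the induced map $H_m(F \otimes_{\Q N} \Q) \to H_m(N)$ is zero for all large $m$.
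\end{lemma}

\begin{proof}
Use the graph on $N$ that joins $x$ to $xs$ for $s \in S$. Define an equivariant chain map $\psi: F \to E_*$ on basis elements, by $\psi(b) = \varepsilon(b)[1]$ in degree $0$ and $\psi(b) = [1] \wedge \psi(\partial b)$ in higher degrees. By induction, for $b$ of degree $i$, the chain $\psi(b)$ is a combination of simplices
$$[1] \wedge [s_1] \wedge [s_1 s_2] \wedge \dots \wedge [s_1 \cdots s_i], \qquad s_j \in S.$$
So in degrees at most $m$, the map $\psi$ lands in $C_*(K_{m+1};\R)$. Condition $(*)$ holds with $n = m+1$ once $m$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tate}]
The class $g$ of an orbit is central in $\pi_1 Y$, and $\pi_1 Y$ is finitely generated because $Y$ is $\Q$-finite. Put $N = \pi_1 Y/\langle g \rangle$, and let $\hat Y$ be the corresponding cover. The circle action lifts to $\hat Y$ and commutes with $N$.

By hypothesis, $C_*(\hat Y)$ is homotopy equivalent to a complex $P$ of finitely generated projective $\Q N$-modules in degrees $0, \dots, d$. Apply the perturbation lemma \cite{cra} to the perturbation $u\Delta$. It shows that $CC(\hat Y)$ is equivalent, over $\Q N$, to $P \otimes \Q[u^{-1}]$ with a differential $\sum_{j \geq 0} \partial_j u^j$. Here $\partial_j$ is a $\Q N$-linear endomorphism of $P$ of degree $2j-1$, so only finitely many $\partial_j$ are nonzero.

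Add complements to make the $P_i$ finitely generated and free, and extend the $\partial_j$ and the augmentation by zero. The resulting complex satisfies the hypothesis of Lemma \ref{bounded}, and contains the previous one as a summand. Hence $H_m^{S^1}(Y) \to H_m(N)$ is zero for large $m$. By Lemma \ref{euler}, $u$ is nilpotent in $H^*_{S^1}(Y)$.

For any $\Q N$-module $W$, the Gysin sequence shows that for $j \geq d$, the map
$$u: H^j_{S^1}(Y;W) \to H^{j+2}_{S^1}(Y;W)$$
is injective. Since $u$ is nilpotent, $H^j_{S^1}(Y;W) = 0$ for $j \geq d$. Taking $W = \Q$ gives the statement on homology. The $\lim$ and $\lim^1$ terms computing $\widehat H_*(Y)$ then vanish.
\end{proof}

\begin{proof}[Proof of Corollary \ref{burghelea}]
Take $Y = L_g B\pi \simeq BZ_g$ and $d = \cd_\Q Z_g$. Then $Y_{hS^1} \simeq BN_g$, and the previous proof gives $H^j(N_g;W) = 0$ for all $W$ and all $j \geq d$.
\end{proof}

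\section{Closed geodesics} \label{geodesic_section}

\subsection{Linear growth}

Let $\sL$ be one of the following spaces:
\begin{enumerate}
\item[(a)] $L\Mt$;
\item[(b)] $\bigcup_{j \geq 1} L_{g^j}$, where $g$ is distorted.
\end{enumerate}
Both are closed under the iteration maps $\gamma \mapsto \gamma^q$. Suppose throughout this subsection that the nonconstant closed geodesics in $\sL$ project to only finitely many geometrically distinct geodesics of $M$. They are then, up to rotation, lifts of iterates of finitely many prime closed geodesics $c_1, \dots, c_s$. We discard any $c_i$ that does not arise in this way.

The critical values of $\ell$ on $\sL$ are discrete, and the nonconstant critical circles are isolated. Fix a field $\F$, and write
$$\sH_*(c) = H_*(\sL^{<\ell(c)} \cup S^1 \cdot c,\; \sL^{<\ell(c)}; \F)$$
for the local homology of a nonconstant closed geodesic. We use the following standard facts \cite{bot,gm,bk}. In case (a), the second and third are local statements, and the first is obtained by lifting deformations from $L_1$.

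\begin{enumerate}
\item The homology of $\sL$ relative to a sublevel set changes only at critical values. If $a > 0$ is critical and $\epsilon$ is small, then $H_*(\sL^{\leq a+\epsilon}, \sL^{<a};\F)$ is the direct sum of the $\sH_*(c)$ over the critical circles at level $a$.
\item $\sH_i(c) = 0$ unless $\ind c \leq i \leq \ind c + 2\dim M$.
\item There is a mean index $\alpha(c) \geq 0$ such that $\ind c^q - q\alpha(c)$ is bounded in $q$. If $\alpha(c) = 0$, then for all large primes $q$ the geodesics $c$ and $c^q$ have index zero and equal nullity, and iteration induces an isomorphism $\sH_*(c) \cong \sH_*(c^q)$.
\end{enumerate}

We also need a lemma of Bangert and Klingenberg \cite{bk}. A proof is included in section \ref{tech_section}.

\begin{lemma} \label{bk}
Let $X$ be a Riemannian manifold, $L$ a component of $LX$ with $L^{<a} \neq \emptyset$, and $\xi \in H_*(L, L^{<a};\F)$. For all large $q$, iteration sends $\xi$ to zero in $H_*(LX, LX^{<qa};\F)$.
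\end{lemma}

In case (b), a loop freely homotopic to $g^j$ can be found with length $o(j)$. Each $c_i$ has an iterate homotopic to a power of $g$, so the infimum of $\ell$ on the component of $c_i^q$ is $o(q)$. Hence
$$\text{all sufficiently high iterates fail to minimize $\ell$ on their components.} \leqno{(**)}$$
In case (a) this is clear, since $L\Mt$ is connected and contains constant loops. The first step of the next proof also follows \cite{bk}.

\begin{proposition} \label{linear}
There is a $\kappa > 0$ such that $H_i(\sL, \sL^{\leq T};\F) = 0$ for every regular value $T \geq \kappa(i+1)$.
\end{proposition}

\begin{proof}
Since there are finitely many $c_i$, there are constants $\kappa_1, \kappa_2 > 0$ such that
$$\ind c \geq \kappa_1 \ell(c) - \kappa_2 \quad \text{whenever } \alpha(c) > 0.$$
By facts (1) and (2), it suffices to show that $\sH_*(c) = 0$ whenever $\alpha(c) = 0$.

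Suppose not. Choose $c$ with $\alpha(c) = 0$ and $\sH_j(c) \neq 0$, where $j$ is as large as possible; this can be done because $j \leq 2\dim M$. By fact (3) and $(**)$, we may replace $c$ by an iterate that does not minimize $\ell$ on its component. Put $a = \ell(c)$.

For every large prime $q$, fact (3) and Lemma \ref{bk} give a nonzero element of $\sH_j(c^q)$ that dies in $H_j(\sL, \sL^{<qa};\F)$. By the exact sequence of a triple, $H_{j+1}(\sL, \sL^{\leq qa+\epsilon};\F) \neq 0$. So some $c' \in \sL$ has $\ell(c') > qa$ and $\sH_{j+1}(c') \neq 0$. In particular $\ind c' \leq j+1$. For large $q$ this forces $\alpha(c') = 0$, contrary to the choice of $j$.
\end{proof}

We will also use that, for a regular value $T$, the space $L_g^{\leq T}$ has the homotopy type of a finite complex. This follows from approximation by broken geodesics.

\subsection{Contractible geodesics}

\begin{proof}[Proof of Theorem \ref{main}(1)]
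Suppose that $M$ has finitely many geometrically distinct contractible closed geodesics. Apply Proposition \ref{linear} in case (a), with $\F = \Q$. For each $m$, choose a regular value $T_m$ between $\kappa(m+2)$ and $\kappa(m+2)+1$. The pair $(L\Mt, L\Mt^{\leq T_m})$ then has no rational homology in degrees at most $m+1$. Consequently
$$H_m^{S^1}(L_1^{\leq T_m}; W) \cong H_m^{S^1}(L_1; W)$$
for every $\Q\pi$-module $W$. By Proposition \ref{split}, the map
$$\theta_*: H_m^{S^1}(L_1^{\leq T_m}; W) \to H_m(\pi; W)$$
has a section that is natural in $W$. We draw two conclusions.

First, $L_1^{\leq T_m}$ is homotopy finite, so its homology commutes with arbitrary products of coefficient modules. By induction with the Gysin sequence, so does its equivariant homology. Hence so does the natural retract $H_m(\pi;-)$. As this holds for every $m$, the Bieri--Eckmann criterion \cite{be} shows that $\Q$ has a resolution by finitely generated projective $\Q\pi$-modules.

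Second, $m \geq CT_m/\log T_m$ for large $m$. Then $\theta_*$ is zero by Theorem \ref{string}. It is also surjective, so $H_m(\pi;W) = 0$ for all $W$.

A sufficiently high syzygy in the resolution is therefore flat and finitely presented, hence projective. So $\pi$ is of type $FP$ over $\Q$.
\end{proof}

\subsection{Distorted elements}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Suppose that the conclusion fails, so that we are in case (b). Each component of $\sL$ contains a closed geodesic minimizing $\ell$. By $(**)$, there are only finitely many components. Thus $g^{2^a}$ is conjugate to $g^{2^b}$ for some $a < b$.

Put $h = g^{2^a}$. Then $h$ is conjugate to $h^{2^{t(b-a)}}$ for every $t \geq 1$. So for every $t$, the component $L_h$ contains a loop fixed by the subgroup $\Z/2^t$ of $S^1$. This loop gives a map $B\Z/2^t \to (L_h)_{hS^1}$, under which $u^k$ pulls back to a generator of $H^{2k}(B\Z/2^t;\Z/2^t)$. Hence $u^k$ has order $2^t$ in $H^{2k}_{S^1}(L_h;\Z/2^t)$.

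Apply Proposition \ref{linear} with $\F = \F_2$, and choose a regular value $T$ between $\kappa(2k+1)$ and $\kappa(2k+1)+1$. The pair $(L_h, L_h^{\leq T})$ has no mod $2$ homology in degrees at most $2k$. So $H^{2k}_{S^1}(L_h, L_h^{\leq T};\Z/2^t) = 0$, and the restriction
$$H^{2k}_{S^1}(L_h;\Z/2^t) \to H^{2k}_{S^1}(L_h^{\leq T};\Z/2^t)$$
is injective for every $t$. It follows that $u^k$ has infinite order in $H^{2k}_{S^1}(L_h^{\leq T};\Z)$.

The Borel construction on $L_h^{\leq T}$ has finitely generated homology in each degree. Therefore $u^k \neq 0$ in $H^{2k}_{S^1}(L_h^{\leq T};\Q)$. But $h$ has infinite order and $T = O(k)$, so for large $k$ this contradicts Theorem \ref{string}.
\end{proof}

\section{Examples} \label{example_section}

\begin{example}{\bf Fundamental groups.}
Theorem \ref{main}(1) applies whenever $\pi$ contains free abelian groups of unbounded rank, as Thompson's groups do. It also applies when some $H_m(\pi;\Q)$ is infinite dimensional, as for Stallings's group. Part (2) applies to the generator $g$ of any Baumslag--Solitar subgroup $\langle g, t \mid tgt^{-1} = g^2 \rangle$.

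Neither hypothesis can be dropped. A closed hyperbolic manifold has no nonconstant contractible closed geodesic, and the positive powers of a nontrivial element are represented by the iterates of a single geodesic.
\end{example}

\begin{example} \label{sharp} {\bf Lamplighters.}
Let $F_2$ be the free group of rank two. The subgroup $N = \bigoplus_{F_2} \Z$ of $\Z \wr F_2$ acts freely on a Cayley graph of valence $6$. Its standard basis contains $m$ elements $a_1, \dots, a_m$ of word length $O(\log m)$. The nonzero class $a_1 \wedge \dots \wedge a_m \in H_m(N)$ is represented by the signed sum, over all orderings, of the simplices $[1, a_{i_1}, a_{i_1}a_{i_2}, \dots]$. These lie in $K_n$ with $n = O(m\log m)$. So Theorem \ref{sparse} is optimal up to the constant.
\end{example}

\begin{example} \label{bass} {\bf Traces of idempotents.}
Burghelea \cite{bur} identifies the summand of $HC_m(\C\pi)$ belonging to an element $g$ of infinite order with $H_m(N_g;\C)$. On Connes's complex, the identification sends
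$$x_0^{-1}x_1 \otimes \dots \otimes x_{m-1}^{-1}x_m \otimes x_m^{-1}gx_0$$
to the simplex $[x_0, \dots, x_m]$ on the set $\langle g \rangle \backslash \pi$.

Let $\mathbf e$ be an idempotent matrix over $\C\pi$; we may assume $\pi$ countable. For even $m$, the $g$-component of the cycle $\operatorname{tr}(\mathbf e^{\otimes (m+1)})$ is carried by $K_{m+1}$, for the graph defined by the support of $\mathbf e$. Its class therefore vanishes for large $m$. The periodicity operator, applied $m/2$ times, takes this class to a nonzero multiple of the Hattori--Stallings trace of $\mathbf e$ at $g$. So that trace is zero, as Bass conjectured.
\end{example}

\section{Proofs of technical results} \label{tech_section}

\subsection{The probability of a tie}

\begin{proof}[Proof of Lemma \ref{tie}]
Number the vertices $v_0, \dots, v_m$ of $\sigma$ in order of first appearance on a walk of length at most $2n$. Then $\sum_j \dist(v_{j-1},v_j) \leq 2n$. Parametrize $\sigma$ by
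$$\mu = [v_0] + \sum_{j=1}^m t_j([v_j] - [v_{j-1}]), \qquad 1 \geq t_1 \geq \dots \geq t_m \geq 0.$$
The parameter domain has volume $1/m!$.

Fix a set $X \subseteq B_\sigma$ of $m+1$ vertices. They share the maximal score $s$ at $\mu$ exactly when $r_x = s + f_x(\mu)$ for $x \in X$, and $r_y \leq s + f_y(\mu)$ for the other $y \in B_\sigma$.

The map $(s,t) \mapsto (s + f_x(\mu))_{x \in X}$ is affine. The columns of its linear part are $(1, \dots, 1)$ and the vectors $(\dist(x,v_j) - \dist(x,v_{j-1}))_{x \in X}$. By the triangle inequality and Hadamard's inequality, its determinant has absolute value at most
$$(m+1)^{(m+1)/2} \prod_{j=1}^m \dist(v_{j-1},v_j) \leq (m+1)^{(m+1)/2}(2n/m)^m =: J.$$

If the determinant is zero, then $X$ ties with probability zero. Otherwise, change variables. Put $z_x = e^{-\lambda(s + f_x(\mu))}$ and $z = \sum_{x \in B_\sigma} z_x$. Since $G'(t) = \lambda e^{-\lambda t}G(t)$, the probability that $X$ ties for first place somewhere on $\sigma$ is at most
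$$J \iint \lambda^{m+1} \Big( \prod_{x \in X} z_x \Big) e^{-z} \, ds\, dt.$$
The sum of the products over all $X$ is at most $z^{m+1}/(m+1)!$. For fixed $t$ we have $ds = -dz/(\lambda z)$, and $\int_0^\infty z^m e^{-z} dz = m!$. Therefore
$$\Pr(A_\sigma^0) \leq \frac{J\lambda^m}{(m+1)!}.$$
The lemma follows from $(m+1)! \geq ((m+1)/e)^{m+1}$.
\end{proof}

\subsection{Resampling}

\begin{proof}[Proof of Lemma \ref{lll}]
We run the algorithm of \cite{mt} without making choices. Call $A$ and $A'$ \emph{neighbors} if $V_A$ meets $V_{A'}$. Take independent copies $r_v(0), r_v(1), \dots$ of each variable. The current value at $v$ is $r_v(k_v)$, where the counter $k_v$ starts at $0$.

In each round, give every event a fresh independent uniform mark in $[0,1]$. Call an event \emph{active} if its mark exceeds those of its other neighbors. Every active event $A$ that occurs for the current values is \emph{resampled}: we add $1$ to $k_v$ for each $v \in V_A$. Distinct neighbors are never resampled in the same round.

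Fix a resampling of $A$. Its \emph{history} consists of the resamplings joined to it by a chain of resamplings, at increasing times, in which consecutive events are neighbors. The history is finite. The \emph{depth} of a member is the greatest length of such a chain. Let $H_i$ be the set of events resampled at depth $i$, so that $H_0 = \{A\}$.

Of two resamplings of neighboring events in the history, the earlier is strictly deeper. Hence the events in $H_i$ have disjoint variable sets, and each event in $H_{i+1}$ has a neighbor in $H_i$. Moreover, if $A' \in H_i$ and $v \in V_{A'}$, then every earlier resampling involving $v$ belongs to the history. So just before this resampling, $k_v$ equals the number of deeper layers that involve $v$.

A given sequence $(H_i)$ with $s$ members in all thus prescribes $s$ disjoint blocks of the variables $r_v(k)$, on each of which a specified event must occur. It arises with probability at most $p^s$. Such a sequence can be encoded by a rooted plane tree with $s$ nodes, in which each node is labelled by a neighbor of its parent. So there are at most $(4R)^s$ of them.

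Successive resamplings of $A$ give different sequences, since they contain $A$ different numbers of times. The expected number of resamplings of $A$ is therefore at most $\sum_s (4pR)^s < \infty$. Almost surely, every counter stabilizes. Every event is almost surely active infinitely often, so none occurs for the final values. The procedure is equivariant and its input has invariant law, so the law of the final values is $N$-invariant.
\end{proof}

\subsection{Iterating a family of loops}

\begin{proof}[Proof of Lemma \ref{bk}]
The class $\xi$ is carried by a map $f: (Q,Q') \to (L, L^{<a})$ from a finite simplicial pair. Since $L$ is connected, we may arrange by homotopy extension that every vertex maps into $L^{<a}$, and add all vertices to $Q'$. Embed $Q$ linearly in Euclidean space. Since $L^{<a}$ is open, we may assume after mollifying that $\varphi(x,t) = f(x)(t)$ is the restriction of a smooth map. Choose $b < a$ with $\ell \leq b$ on $f(Q')$.

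Order the vertices $v_i$ of $Q$. For $x = \sum t_i v_i$, let $\beta_x$ be the step function on $\R/q\Z$ that spends time $qt_i$ at $v_i$, in order. Put
$$\eta_x(t) = \int_t^{t+1} \beta_x(s)\, ds.$$
This is a loop in the smallest simplex containing $x$. It depends continuously on $x$ in the $H^1$ topology, and its speed is bounded independently of $x$ and $q$. On all but at most $2(\dim Q + 1)$ of the intervals $[i,i+1]$, it is constant at a vertex.

For $0 \leq \tau \leq 1$, define
$$\gamma_{x,\tau}(t) = \varphi\big((1-\tau)x + \tau\eta_x(qt),\; qt\big), \qquad t \in \R/\Z.$$
Then $\gamma_{x,0} = f(x)^q$. Suppose that $x \in Q'$ or that $\tau = 1$. On each nonexceptional interval, the first argument of $\varphi$ is then a constant point of $Q'$. On each exceptional interval, the energy is bounded in the variable $qt$. Hence
$$\ell(\gamma_{x,\tau})^2 \leq q^2 b^2 + O(q),$$
uniformly in such $x$ and $\tau$. For large $q$ this is less than $q^2a^2$. So the iterated family is homotopic, as a map of pairs, to a map into $LX^{<qa}$.
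\end{proof}

\end{document}
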